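\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\bK}{\mathbf K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Non-vanishing of cuspidal periods over small subgroups of $\GL_n$}
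\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a connected reductive subgroup of $\GL_n$ over a number field, containing the center. Assume that $H$ is anisotropic modulo the center or acts irreducibly, and that $\dim H\le \eps n^2$ for a certain absolute constant $\eps>0$. We prove that every cuspidal representation of $\GL_n$ has a non-zero $H$-period against every non-zero bounded automorphic function on $H$ with the opposite central character. Thus, in contrast with spherical periods, there is no further local or global obstruction. In particular, for large $n$ every cuspidal representation has a non-zero toric period for every field extension of degree $n$ and every compatible character. The proof recovers an integral of the Whittaker function from the period, by a circle method on the flag variety.
\end{abstract}
\maketitle

\section{Introduction}

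Let $K$ be a number field with ring of adeles $\A$. Let $G=\GL_n$, with center $Z$, and let $H\supset Z$ be a connected reductive $K$-subgroup with Lie algebra $\fh$. Put $\bar H=H/Z$ and $[H]=\bar H(K)\backslash \bar H(\A)$. Let $\pi$ be the space of smooth vectors of an irreducible unitary cuspidal representation of $G(\A)$, with central character $\omega$. A \emph{test function} is a bounded continuous function $\sigma$ on $H(K)\backslash H(\A)$ with central character $\omega^{-1}$. It defines the period
$$\cP_\sigma(\varphi)=\int_{[H]}\varphi(h)\sigma(h)\,dh,\qquad \varphi\in\pi.$$

The first question about a period is whether it vanishes on a given $\pi$. Gourevitch and Sayag \cite{GS} found a geometric necessary condition, valid for any reductive $G$. If $\cP_1\ne0$ on $\pi$, then the nilpotent elements that support Fourier coefficients of $\pi$ lie, at every place, in the closure of $G\cdot\fh^\perp$. This accounts for many of the vanishing theorems of Ash, Ginzburg and Rallis \cite{AGR}.

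Here we study the converse: when does a Fourier coefficient force a period to be non-zero? For spherical $H$ geometry does not suffice. By Waldspurger's theorem \cite{Wal}, a toric period on $\GL_2$ can vanish because of a local root number, or because a central $L$-value is zero. Our main result shows that both kinds of obstruction disappear for smaller subgroups.

\begin{introthm}[\S\ref{sec:main}]\label{thm:main}
There is an absolute constant $\eps>0$ with the following property. Suppose that $\dim H\le\eps n^2$, and that either $\bar H$ is $K$-anisotropic or $H$ acts irreducibly on $K^n$. Then for every $\pi$ and every test function $\sigma\ne0$, the functional $\cP_\sigma$ is non-zero on $\pi$.
\end{introthm}

Equivalently, the restrictions of the elements of a single $\pi$ are dense in $L^1([H],\omega)$. The exponent $2$ is best possible, since symplectic periods of cusp forms vanish \cite{JR}. We do not compute $\eps$, and the theorem says nothing about small $n$.

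The earlier non-vanishing results for general $H$ that we know of allow one of the two representations to vary. The method of Burger and Sarnak \cite{BS,HL} fixes $\pi$ and produces some $\sigma$. Poincar\'e series \cite{PS} fix $\sigma$ and produce some $\pi$. For Gan--Gross--Prasad pairs, Nelson and Venkatesh \cite{NV} fix $\pi$ and average over $\sigma$. With both fixed, one can sometimes use a Fourier expansion along a unipotent $K$-subgroup normalized by $H$, but an irreducible $H$ normalizes no such subgroup other than the trivial one.

\begin{introcor}[\S\ref{sec:main}]\label{cor:tor}
There is an absolute $n_0$ such that the following holds for $n\ge n_0$. Let $L/K$ be a field extension of degree $n$, embedded in $\mathrm{Mat}_n(K)$, and let $\chi$ be a Hecke character of $L$ with $\chi|_{\A^\times}=\omega^{-1}$. Then
$$\int_{L^\times\A^\times\backslash\A_L^\times}\varphi(t)\chi(t)\,dt\ne0\quad\text{for some }\varphi\in\pi.$$
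\end{introcor}

\begin{introcor}[\S\ref{sec:main}]\label{cor:simple}
Let $n\ge n_0$. Suppose that the derived group of $H$ is absolutely almost simple, acts absolutely irreducibly, and is none of $\SL_n,\mathrm{SO}_n,\mathrm{Sp}_n$. Then $\pi$ pairs non-trivially with every non-zero cusp form on $H$ of central character $\omega^{-1}$. If $\omega=1$, then $\cP_1\neq0$ on $\pi$.
\end{introcor}

An example is the image of $\mathrm{Sym}^{n-1}:\GL_2\to\GL_n$. Theorem \ref{thm:main} also applies to $\GL_a\otimes\GL_b\subset\GL_{ab}$ whenever $a$ and $b$ are both large.

\begin{introcor}[\S\ref{sec:main}]\label{cor:radon}
Let $H$ be as in Theorem \ref{thm:main}. A cusp form on $\mathrm{PGL}_n$ is determined by its integrals over the translates $[H]g$, $g\in G(\A)$.
\end{introcor}

The theorem comes from a formula that links the period to the Whittaker coefficient. A generic conjugate of $H$ is in general position in the sense of \S\ref{sec:geo}.

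\begin{introthm}[\S\ref{sec:limit}]\label{thm:limit}
Let $H$ be as in Theorem \ref{thm:main} and in general position. There are a finite place $v$, Whittaker functions $W_m$ of $\pi_v$ and compact open subgroups $U_m\subset\bar H(K_v)$ with the following property. Let $W^v$ be a factorizable Whittaker function away from $v$, and let $\varphi_m\in\pi$ have Whittaker function $W_m\otimes W^v$. Then for every test function $\sigma$,
$$\lim_{m\to\infty}\frac{\cP_\sigma(\varphi_m)}{\vol(U_m)}=\int_{\bar H(\A^v)}W^v(h)\sigma(h)\,dh,$$
and the integral converges absolutely. The same $v$ serves for all conjugates of $H$ in general position.
\end{introthm}

The $W_m$ are translates of Howe vectors (see \cite{Rod,MW,Bar}). The form $\varphi_m$ has a sharp peak at each rational flag. Rankin--Selberg theory shows that a flag of complexity $R$ gives a peak of size $O(R^{-n/20})$. A gap principle shows that the peaks of complexity at most $R$ meet $[H]$ in volume $O(R^{Cs}\vol(U_m))$, where $s$ is much smaller than $n$. So only peaks of bounded complexity matter, and these come from $H(K)$.

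The peaks are a $p$-adic counterpart of the large values in the cusp found by Brumley and Templier \cite{BT}. Our use of microlocalized vectors and of stability is influenced by \cite{NV}.

\section{Preliminaries}

The letter $C$ denotes absolute constants, and $\eps$ is small in terms of them. Note that $\dim H\le \eps n^2$ forces $n$ to be large. Constants implied by $\ll$ and $O$ may depend on all fixed data, such as $K,n,H,\pi,W^v$, but never on the parameters $m,Q,R$.

\subsection{Heights}
Let $V=K^n$ be the space of column vectors, $E_i=\mathrm{span}(e_1,\dots,e_i)$ and $E^{>i}=\mathrm{span}(e_{i+1},\dots,e_n)$. Let $B\supset N$ be the upper triangular Borel subgroup and its unipotent radical. Let $\alpha_i$ be the simple roots and $\delta=\prod|\alpha_i|^{i(n-i)}$. Let $\bK=\prod\bK_w$ be the standard maximal compact subgroup. Throughout, $j=\lfloor n/2\rfloor$.

We use the maximum norm at finite places, the Euclidean norm at real places and the squared Hermitian norm at complex places. For $g\in G(K_w)$ put
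$$\sz g=\max_i\|\wedge^ig\|\,|\det g|^{-i/n}=\exp(\|\beta\|_1/2),$$
where $\beta$ is the vector of logarithms of the singular values of $g$, shifted to have sum zero. This function is submultiplicative and $\sz{g^{-1}}=\sz g$. For adelic elements we take products over all places.

For an $i$-dimensional $F\subset V$ with Pl\"ucker vector $p_F$, and $x\in G(\A)$, put
$$\Ht(F,x)=\|x^{-1}p_F\|\,|\det x|^{i/n},\qquad \Ht(F)=\Ht(F,1)\ge1.$$
Then $\sz x^{-1}\le\Ht(F,x)/\Ht(F)\le\sz x$. If $x\in N(\A)t\bK$ with $t$ diagonal, then
\begin{equation}\label{=ht}
\Ht(E_i,x)=\prod_l|\alpha_l(t)|^{-c_{il}},\qquad c_{il}=\tfrac1n\min(i,l)(n-\max(i,l))\le\min(l,n-l).
\end{equation}
We have $\Ht(F^\perp)=\Ht(F)$. By \cite{BV}, every $F$ has a basis the product of whose heights is $\ll\Ht(F)$. We will also need the following form of strong approximation.

\begin{thm}[{\cite[Theorem 1.1]{CLX}}]\label{thm:CLX}
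Let $\mathcal X\subset\SL_n$ be an open $K$-subvariety whose complement has codimension at least $2$. Then $\mathcal X(K)$ is dense in $\mathcal X(\A^v)$ for every place $v$.
\end{thm}

\subsection{Whittaker functions}
Fix a non-trivial character $\psi$ of $K\backslash\A$ and put $\psi(\nu)=\psi(\sum\nu_{i,i+1})$ on $N(\A)$. Let $P\supset\GL_{n-1}$ be the mirabolic subgroup, and $N'=N\cap\GL_{n-1}$. We use three standard facts about the Whittaker model of $\pi_w$.

\begin{enumerate}
\item[(W1)] The integral $I_\tau(W)=\int_{N'\backslash\GL_{n-1}}|W(h)|^2|\det h|^\tau dh$ converges for $\tau\ge0$ and is continuous in $W$ \cite{JS}. For finite $w$, $I_0$ is $G(K_w)$-invariant \cite{Ber}.
\item[(W2)] The Satake parameters have modulus between $q_w^{-1/2}$ and $q_w^{1/2}$, and the Euler product of $L(1+\tau,\pi\times\widetilde\pi)$ converges for $\tau>0$ \cite{JS}. Hence, by the Whittaker expansion and Parseval's identity, for factorizable $\varphi$ and $\tau>0$,
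$$\int_{P(K)\backslash P(\A)}|\varphi(p)|^2|\det p|^\tau d_rp=\prod_wI_\tau(W_w)<\infty.$$
\item[(W3)] Every smooth $(N',\psi)$-equivariant function on $\GL_{n-1}(K_w)$ with compact support modulo $N'$ is the restriction of a Whittaker function \cite{GK,Jac,Kem}.
\end{enumerate}

\begin{lemma}\label{lem:gauge}
For $g\in N(K_w)t\bK_w$ we have $|W(g)|\ll\delta(t)^{1/5}$ and $|W(g)|\ll\Ht(E_j,g)^{-n/10}$. For the normalized spherical $W$ at almost all $w$, the constants are $1$.
\end{lemma}
\begin{proof}
By (W1) and Sobolev's inequality, $|W(g)|^2\ll\prod|\alpha_i(t)|^{i(n-1-i)}$. Passing to the contragredient gives the exponents $(i-1)(n-i)$. The geometric mean bounds $|W(g)|$ with exponents $(2i(n-i)-n)/4\ge i(n-i)/5$. We may insert arbitrary negative powers of the large $|\alpha_i(t)|$, by applying root vectors at Archimedean places and by the support condition at finite ones. Both bounds follow, the second by \eqref{=ht}.

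For spherical $W$, Shintani's formula and (W2) give the bound with constant $1$ and exponents $i(n-i)/2-\min(i,n-i)$, as soon as $q_w\ge n^2$.
\end{proof}

\section{Preliminaries on the geometry of $H$}\label{sec:geo}

\subsection{Small subgroups}
We prove the theorems for the following wider class.

\begin{defn}
The group $H$ is \emph{$\eps$-small} if $\dim H\le\eps n^2$, the volume of $[H]$ is finite, and the vector $\beta\in\mathbb Z^n$ of weights of any $K$-rational cocharacter of $H\cap\SL_n$ satisfies $\|\beta\|_\infty\le\eps\|\beta\|_1$.
\end{defn}

\begin{lemma}\label{lem:small}
For every $\eps$ there is $\eps'$ such that a group satisfying the hypotheses of Theorem \ref{thm:main} with $\eps'$ is $\eps$-small.
\end{lemma}
\begin{proof}
Only the last condition, for irreducible $H$, needs proof. The constituents of $V\otimes\bar K$ are Galois conjugate, so $\beta$ has the same weights on each. Write one of them as $\bigotimes V_i$, where $V_i$ is a non-trivial irreducible module of a simple factor $H_i$, with highest weight $\mu_i$.

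As a function of a random weight vector, $\beta$ is a sum of independent variables $\beta_i$ of mean zero. Thus $\|\beta\|_1=n\,\mathbb E|\beta|\ge n\,\mathbb E|\beta_i|$. It suffices to show that the ratios $u_i=\|\beta_i\|_\infty/\mathbb E|\beta_i|$, for $\beta_i\ne0$, have sum at most $\eps n$. Clearly $u_i\le\dim V_i$. Computing the trace form by the Casimir operator gives
$$u_i\le\frac{\|\beta_i\|_\infty^2}{\mathbb E\beta_i^2}\le\frac{(\mu_i,\mu_i)}{(\mu_i,\mu_i+2\rho_i)}\dim H_i.$$
There are at most $\log_2n$ factors, and all but at most one have $\dim V_i\le\sqrt n$. For the remaining one, either $u_i\le\dim H_i\le n^{3/4}$, or $H_i$ is classical of rank $l\ge n^{3/8}/C$. In the second case $\dim V_i\le l^3/8$. By Weyl's dimension formula (cf.\ \cite[Theorem 5.1]{Lub}), $V_i$ then occurs in a tensor product of at most two copies of the standard module or its dual. Hence $u_i\le Cl\le C\sqrt{\dim H}$.
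\end{proof}

From now on $H$ is $\eps$-small. In the next three statements we work over $\bar K$. Let $\kappa$ be the largest number of roots of $H$ that are non-orthogonal to a single weight of $V$. A \emph{weight subspace} is a step of the filtration of $V$ defined by a cocharacter of $H$. These subspaces form finitely many $H$-orbits.

\begin{lemma}\label{lem:kappa}
We have $\kappa\le C\eps^{1/4}n$. Moreover:
\begin{enumerate}[(i)]
\item The varieties $\{Y\in\fh:\operatorname{rank}Y\le r\}$ and $\{h\in H:\operatorname{rank}(h-1)\le r\}$ have dimension at most $(4\kappa+2)r$.
\item The orbit of an $i$-dimensional weight subspace has dimension at most $\kappa\min(i,n-i)$.
\item Every real cocharacter $\beta$ satisfies $\sum_\alpha|\alpha(\beta)|\le\kappa\|\beta\|_1$, the sum being over the roots of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
By inspection of the root systems, a root is non-orthogonal to at most $c_0=C\sqrt{\dim H}$ roots. Let the weight $\mu$ attain $\kappa$. There are at least $\kappa(\kappa-c_0)$ ordered pairs of orthogonal roots $\alpha,\alpha'$ that are both non-orthogonal to $\mu$. Each weight equals $s_\alpha s_{\alpha'}\mu$ for at most $4c_0$ of them. Indeed, $\alpha$ must be non-orthogonal to a member of any one such pair, and it determines $\alpha'$ up to sign. So $\kappa(\kappa-c_0)\le4c_0n$, which bounds $\kappa$.

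Every root $\alpha$ is non-orthogonal to some weights $\mu$ and $s_\alpha\mu$, and $|\alpha(\beta)|\le|\mu(\beta)|+|s_\alpha\mu(\beta)|$. This gives (iii). It also shows that at most $\kappa r$ roots are non-zero on a semisimple element of rank $r$.

A nilpotent $Y$ of rank at most $r$ lies in an $\mathfrak{sl}_2$-triple whose neutral element has rank at most $2r$. So its orbit has dimension at most $2\kappa r$. In the cone of elements of rank at most $r$, the nilpotent ones are cut out by $r$ equations. The cone therefore has dimension at most $(2\kappa+1)r$. In the group case, translate a component so that it passes through $1$, and take logarithms. This at most doubles the rank, and proves (i).

For (ii), a root vector kills a weight subspace if its root is orthogonal to all the weights of that subspace. The same applies to the annihilator in $V^*$.
\end{proof}

\subsection{General position}
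Let $s$ be the least multiple of $4$ exceeding $20(\kappa+1)+4\sqrt{\dim H}$. Thus $s\le C\eps^{1/4}n$. Put
$$b=2s,\qquad j_-=\lfloor0.49n\rfloor,\qquad j_+=n-j_-.$$
The \emph{$s$-corner} of a matrix is its lower left $s\times s$ block. We say that $H$ is in \emph{general position} if the following hold.
\begin{enumerate}
\item[(G1)] Every non-scalar element of $H$ or of $\fh$ has a non-zero $s$-corner.
\item[(G2)] Let $V'$ be a weight subspace of dimension $i$. If $i\le n/2$ then $\dim(V'\cap E_{j_+})\le i/10$. If $i>n/2$ then $\codim(V'+E_{j_-})\le(n-i)/10$.
\end{enumerate}

\begin{prop}\label{prop:X}
There is an open $K$-subvariety $\mathcal X\subset\SL_n$, with complement of codimension at least $2$, such that $\gamma H\gamma^{-1}$ is in general position for all $\gamma\in\mathcal X$.
\end{prop}
\begin{proof}
Let $Y$ be a matrix with $r=\min_\lambda\operatorname{rank}(Y-\lambda)\ge1$, and put $\rho=\min(\lceil r/2\rceil,s/4)$. We claim that the $s$-corner of $\gamma Y\gamma^{-1}$ vanishes in codimension at least $\rho s/2$.

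By the rational canonical form, scaled conjugates of $Y$ degenerate to a nilpotent matrix of rank $r$. This degenerates further to a matrix of square zero and rank $\rho$. By semicontinuity on the flag variety it suffices to treat the last matrix. Its conjugates are the products $uu^*$ of full rank matrices of sizes $n\times\rho$ and $\rho\times n$, subject to the $\rho^2$ equations $u^*u=0$. Among all pairs $(u,u^*)$, the corner vanishes in codimension $\min_t((\rho-t)(s-t)+ts)\ge\rho s-\rho^2/4$. Subtracting $\rho^2$ proves the claim.

By the choice of $s$ we have $\rho s/2\ge\min((4\kappa+2)r,\dim H)+2$. By Lemma \ref{lem:kappa}(i), condition (G1) therefore fails only in codimension at least $2$.

For $i\le n/2$ and $d>i/10$, the Schubert condition $\dim(\gamma V'\cap E_{j_+})\ge d$ has codimension $d(d+j_--i)\ge d(n/25-1)\ge\kappa i+2$. The other half of (G2) is dual. Now apply Lemma \ref{lem:kappa}(ii), and remove from $\SL_n$ the closure of the bad set.
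\end{proof}

The next lemma is the usual Hilbert--Mumford computation. Let $\beta$ be a real cocharacter with weights $\beta_1\le\dots\le\beta_n$ of sum zero. When $\beta_i<\beta_{i+1}$, let $V_i$ be the sum of the weight spaces of weight at most $\beta_i$. For a $j$-dimensional $\Lambda$, put $r_i=\dim(\Lambda\cap V_i)$ if $i\le n/2$, and $r_i=\codim(\Lambda+V_i)$ otherwise.

\begin{lemma}\label{lem:HM}
If $r_i\le\min(i,n-i)/10+r$ for all such $i$, then $p_\Lambda$ has a non-zero component of weight at least $\|\beta\|_1/10-2r\|\beta\|_\infty$.
\end{lemma}
\begin{proof}
The top weight of $p_\Lambda$ is $\sum_{i>n-j}\beta_i-\sum_ir_i(\beta_{i+1}-\beta_i)$. The first sum is at least $\|\beta\|_1/5$. Also $\sum_i\min(i,n-i)(\beta_{i+1}-\beta_i)=\min_c\|\beta-c\|_1\le\|\beta\|_1$.
\end{proof}

Normalize Haar measures so that $\vol\bar H(\cO_w)=1$ for almost all $w$. By the Cartan decomposition and Lemma \ref{lem:kappa}(iii),
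\begin{equation}\label{=vol}
\vol\{h\in\bar H(K_w):\sz h\le R\}\ll R^{\kappa+1}.
\end{equation}

\begin{prop}\label{prop:conv}
For $\gamma$ in a compact subset of $\mathcal X(K_w)$ and $h\in H(K_w)$ we have
\begin{equation}\label{=stab}
\Ht(E_j,\gamma h)\gg\sz h^{1/5}.
\end{equation}
The integral $\int_{\bar H(K_w)}|W(\gamma h)|dh$ converges locally uniformly in $\gamma$. For almost all $w$, normalized spherical $W$ and $\gamma\in\mathcal X(\cO_w)$, it equals $1+O(q_w^{-2})$. Consequently $\gamma\mapsto\int_{\bar H(\A^v)}W^v(\gamma h)\sigma(h)dh$ is a continuous function on $\mathcal X(\A^v)$, given by an absolutely convergent integral.
\end{prop}
\begin{proof}
Write $h=k_1tk_2$, with $t$ in a split torus and $k_1,k_2$ in a compact set. By (G2), Lemma \ref{lem:HM} applies with $r=0$ to $\Lambda=(\gamma k_1)^{-1}E_j$ and the weights of $t^{-1}$. So $p_\Lambda$ has a non-zero projection to the sum of the weight spaces of weight at least $\|\beta\|_1/10$. Only finitely many projections occur as $t$ varies, so compactness gives \eqref{=stab}.

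For almost all $w$ we can take $k_1,k_2\in H(\cO_w)$, and (G2) holds over the residue field for the points of $\mathcal X(\cO_w)$. The constant in \eqref{=stab} is then $1$.

By Lemma \ref{lem:gauge} we get $|W(\gamma h)|\ll\sz h^{-n/50}$, and \eqref{=vol} gives convergence. At almost all places, a non-trivial double coset has $\sz t\ge q_w^{1/2}$ and volume $\ll\sz t^\kappa$, uniformly in $w$. The remaining assertions follow.
\end{proof}

\subsection{A regular nilpotent element}
Let $\xi_0$ be the shift $e_i\mapsto e_{i+1}$, $e_n\mapsto0$. Put $E'=E^{>n-b}$.

\begin{lemma}\label{lem:xi}
There is $\nu_0\in N(\bar K)$ such that $\xi=\nu_0\xi_0\nu_0^{-1}$ has the following properties.
\begin{enumerate}[(i)]
\item We have $\xi E'\subset E^{>3b}$, and $\xi:E'\to E^{>3b}/E'$ is injective.
\item If $\dim\Phi=j$ and $\dim(\Phi+\xi\Phi)\le j+g$ with $g\ge1$, then $\dim(\Phi\cap E^{>j_+})\le Cg$ and $\codim(\Phi+E^{>j_-})\le Cg$.
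\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu\in N$ be generic and $\xi'=\nu\xi_0\nu^{-1}$. We need two open conditions. First, the upper left $3b\times3b$ block $\xi_1'$ and the lower right $b\times b$ block $\xi_2'$ have no common eigenvalue. This holds for $\nu=1+e_1e_{3b+1}^*$. Second, the block in rows $3b+2,\dots,4b+1$ and the last $b$ columns is invertible. This holds for $\nu=1+\sum_{i=1}^b(i-b-1)e_{3b+i}e^*_{n-b+i}$.

Let $Y$ be supported in the upper right $3b\times b$ block. Conjugation by $1+Y$ adds $Y\xi'_2-\xi'_1Y$ to that block of $\xi'$, and preserves the invertible block. By the first condition, some $Y$ makes the upper right block zero. Then $\nu_0=(1+Y)\nu$ satisfies (i).

Let $\mathcal S_g$ be the variety of $\Phi^0$ with $\dim\Phi^0=j$ and $\dim(\Phi^0+\xi_0\Phi^0)\le j+g$. Each $\Phi^0$ is invariant under a perturbation of $\xi_0$ of rank at most $g$. The eigenspaces of the perturbed operator have dimension at most $g+1$, so $\Phi^0$ is generated under it by $g+1$ vectors. Hence $\dim\mathcal S_g\le4gn$.

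Fix $\Phi^0$. Orbits of $N$ are transversal to the opposite Schubert cells. So the set of all pairs $(\nu,Y)$ with $\dim((1+Y)\nu\Phi^0\cap E^{>j_+})\ge r$ has codimension at least $r(j_+-j)$. This condition persists if we change $Y$ while keeping its restriction to a suitable $r$-dimensional subspace. The projection of the set to $N$ thus has codimension at least $r(j_+-j-3b)$. For $r>Cg$ this exceeds $\dim\mathcal S_g$, so a generic $\nu$ avoids these projections for all $\Phi^0$. The second bound in (ii) is dual.
\end{proof}

\section{Howe vectors}\label{sec:Howe}

Choose a finite place $v$ at which $\pi$ and $\psi$ are unramified, such that $\nu_0\in N(\cO_v)$ and the injectivity in Lemma \ref{lem:xi}(i) holds over the residue field. Almost every place that splits completely in the field of definition of $\nu_0$ will do. This choice depends on $H$ only through $s$.

Let $\varpi$ be a uniformizer, $q$ the size of the residue field, and $m$ a large integer. Put
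$$T=q^m,\qquad a=\diag(\varpi^{2mi})_{i=1}^n,\qquad K_m=1+\varpi^m\mathrm{Mat}_n(\cO_v),\qquad J=aK_ma^{-1}.$$
Thus $|\alpha_i(a)|=T^2$. The character $1+X\mapsto\psi(\varpi^{-2m}\tr\xi_0X)$ of $K_m$ gives a character of $J$. It equals $\psi$ on $N_m=J\cap N(K_v)$, and is trivial on the lower triangular part of $J$, which lies in $\bK_v$.

Let $W_m^0$ be the $\psi^{-1}$-weighted average over $N_m$ of the right translates of the normalized spherical Whittaker function. By the Iwahori factorization it is equivariant under $J$, and $W_m^0(1)=1$. Put $d=n(n-1)/2$.

\begin{lemma}\label{lem:norm}
We have $I_0(W_m^0)\ll T^d\delta(a)^{-1}$.
\end{lemma}
\begin{proof}
Suppose that $W_m^0(h)\ne0$ with $h\in\GL_r$, $r<n$. Translating by the $(r+1)$-st column of $N_m$ gives $(h-1)_{ri}\in\varpi^{m+2m(r-i)}\cO_v$ for $i\le r$. Thus $h\in N'\GL_{r-1}(J\cap\GL_r)$. By induction, $W_m^0|_{\GL_{n-1}}$ is supported on $N'(J\cap\GL_{n-1})$, where it has modulus $1$. The volume of this set modulo $N'$ is $\asymp\prod_{i\le r<n}T^{-1-2(r-i)}=T^d\delta(a)^{-1}$.
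\end{proof}

Fix $W^v$. Let $\varphi\in\pi$ have Whittaker function $W^v$ times the normalized spherical one at $v$. Define
\begin{equation}\label{=phim}
\varphi_m(x)=\frac1{\vol N_m}\int_{a\nu_0a^{-1}N_m}\varphi(x\nu)\psi(\nu)^{-1}d\nu,\qquad \Psi(z)=\varphi_m(za^{-1}).
\end{equation}
The $v$-component $W_m$ of $\varphi_m$ is a translate of $W_m^0$, up to a scalar of modulus $1$. Each Archimedean derivative of $\Psi$ is bounded uniformly in $m$, and
\begin{equation}\label{=eq}
\Psi(z(1+X))=\psi(\varpi^{-2m}\tr\xi X)\Psi(z),\qquad1+X\in K_m.
\end{equation}

Let $x\in G(\A)$ and $z=xa$. By reduction theory there is $\gamma\in G(K)$ with $\gamma z\in Z(\A)\Omega_Bt\bK$. Here $\Omega_B\subset B(\A)$ is a fixed compact set whose elements have diagonal entries of modulus $1$. The matrix $t$ is diagonal with positive real entries, embedded diagonally at the Archimedean places, and $|\alpha_i(t)|\gg1$. Choose $\gamma$ depending only on $z\bK_v$, and put
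$$F_i=\gamma^{-1}E_i,\quad\Phi_i=z_v^{-1}(F_i\otimes K_v),\quad y_i=\frac{|\alpha_i(t)|}{T^2},\quad R(x)=\prod_i\max(y_i,y_i^{-1})^{\min(i,n-i)}.$$

For an $i$-element set $I\subset\{1,\dots,n\}$ put $\|I\|=\sum_{l\in I}l-i(i+1)/2$. For $\Phi\subset K_v^n$ with Pl\"ucker vector $(p_I)$ of norm $1$, define $D(\Phi)\ge1$ by
$$D(\Phi)^{-1}=\max_I|p_I|T^{-2\|I\|}.$$
We have $x_v^{-1}F_i=a\Phi_i$, so $\Ht(F_i,x)D(\Phi_i)=T^{i(n-i)}\Ht(F_i,z)$. By \eqref{=ht} this gives
\begin{equation}\label{=HD}
\Ht(F_i,x)D(\Phi_i)\le R(x),\qquad\text{and hence}\qquad \Ht(F_i),\,D(\Phi_i)\le R(x)\sz x.
\end{equation}

Call a pair $\Phi\subset\Phi'$ \emph{compatible} if $|f^*\xi f|\le T^{-1}\|f^*\|\|f\|$ for all $f\in\Phi$ and all row vectors $f^*\in\Phi'^\perp$. Call $x$ \emph{relevant} if all $y_i\le T$, and $(\Phi_i,\Phi_{i'})$ is compatible whenever $\prod_{l=i}^{i'}T^2y_l\ge T^3$.

\begin{prop}\label{prop:sup}
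\begin{enumerate}[(i)]
\item If $x$ is not relevant then $\varphi_m(x)\ll_AT^{-A}$ for every $A$.
\item For all $x$ we have $\varphi_m(x)\ll R(x)^{-n/20}$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $z\in\Omega_Bt\bK$ and $t_n=1$.

(i) For $i\le i'$ let $\Psi_{i,i'}$ be the constant term of $\Psi$ along the abelian group $1+\mathrm{Hom}(V/E_{i'},E_i)$, which is normalized by $B$. Since $\Psi$ is $K_{2m}$-invariant, the frequencies in its Fourier expansion at $z$ have entries in a fractional ideal of norm $\asymp T^{-2}$. Integration by parts at the Archimedean places gives
\begin{equation}\label{=ct}
\Psi(z)-\Psi_{i,i'}(z)\ll_A\big(T^{-2}|t_i/t_{i'+1}|\big)^{-A}\max_\partial\sup_{\nu\in N(\A)}|\partial\Psi(\nu z)|,
\end{equation}
where $\partial$ runs over finitely many fixed derivatives. By cuspidality $\Psi_{i,i}=0$. By \eqref{=eq}, applied to $X=ff^*$, we have $\Psi_{i,i'}(z)=0$ unless $(\Phi_i,\Phi_{i'})$ is compatible. This proves (i).

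(ii) Write $z=tg$, with $g$ in a fixed compact set, and let $\tau=1/n$. The $v$-component of $\Psi(\cdot\,g)$ is invariant under $K_{2m+O(1)}$. So on $\GL_{n-1}$ it is supported where $|\det|\ll T^{2d}$. By (W1), (W2) and Lemma \ref{lem:norm},
\begin{equation}\label{=RS}
\int_{P(K)\backslash P(\A)}|\partial\Psi(pg)|^2|\det p|^\tau d_rp\ll T^{d+2d\tau}\delta(a)^{-1}.
\end{equation}

Let $\mathcal U\subset P(\A)$ be the product of $P\cap K_{m+O(1)}$ and a small fixed neighborhood of $1$ away from $v$. Its volume is $\asymp T^{-2d}$. By \eqref{=eq} and Sobolev's inequality,
$$|\Psi(z)|^2\ll T^{2d}|\det t|^{-1}\sum_\partial\int_{t\mathcal U}|\partial\Psi(pg)|^2d_rp.$$
Counting matrix entries, the fibers of $t\mathcal U\to P(K)\backslash P(\A)$ have size $\ll\prod_{\alpha>0}\max(1,|\alpha(t)|/T)$.

For a root $\alpha$ of height $h_\alpha$ write $|\alpha(t)|=T^{2h_\alpha}y^\alpha$. We have $|\det t|=T^{2d}\prod y_i^i$ and $T^d\delta(a)^{-1}=\prod_\alpha T^{1-2h_\alpha}$. So \eqref{=RS} gives
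$$|\Psi(z)|^2\ll\prod_{\alpha>0}\max(y^\alpha,T^{1-2h_\alpha})\prod_iy_i^{-i(1+\tau)}.$$

The pinned outer automorphism of $G$ preserves $J$ and its character, and exchanges $y_i$ with $y_{n-i}$. Since $\nu_0$ can be absorbed in $\bK$, the same bound holds with $-(n-i)(1+\tau)$ as the last exponent. By the geometric mean it holds with $-(n+1)/2$.

Put $y_i^-=\min(y_i,1)$. As $y_i\gg T^{-2}$, we have $T^{1-2h_\alpha}\ll((y^-)^\alpha)^{1-1/(2h_\alpha)}$. The total exponent of $y_i^-$ is therefore at least
$$\tfrac34i(n-i)-\tfrac14-\tfrac{n+1}2\ge\tfrac15i(n-i).$$
The $y_i>1$ occur with exponents at most $n^2$. All this applies also to $\partial\Psi(\nu z)$. If some $y_i>1$, apply \eqref{=ct} with $i=i'$ and $y_i$ maximal. In all cases we obtain
$$|\Psi(z)|\ll_A\prod_{y_i\le1}y_i^{i(n-i)/10}\prod_{y_i>1}y_i^{-A}.$$
Since $i(n-i)\ge\frac n2\min(i,n-i)$, this proves (ii).
\end{proof}

\section{Counting rational flags}\label{sec:count}

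Let $H$ be in general position. Fix a small compact open subgroup $U\subset(H\cap\SL_n)(K_v)\cap K_1$, and identify it with an open subgroup of $\bar H(K_v)$. By (G1) we may assume that $\|h-1\|$ is comparable with the norm of the $s$-corner of $h$, for $h\in U$.

For a matrix $Y$, let $Y_\square$ be its $b$-corner extended by zero. For $h\in U$ put $X=a^{-1}(h-1)a$, so that $|X_{li}|=T^{2(l-i)}|(h-1)_{li}|$. We have $l-i>n-b$ in the $s$-corner, and $l-i<n-b$ outside the $b$-corner. Hence
\begin{equation}\label{=X}
\|X\|\gg T^{2(n-b+1)}\|h-1\|,\qquad X=X_\square+O(T^{-4}\|X\|).
\end{equation}
Put $U_m=U\cap J=\{h:\|X\|\le T^{-1}\}$. Lemma \ref{lem:xi}(i) gives $\tr\xi X_\square=0$ and $X_\square\xi X_\square=0$. So $\varphi_m$ is right $U_m$-invariant, by \eqref{=eq}. Also, if $c=1+X$ is bounded then
\begin{equation}\label{=conj}
c\xi c^{-1}=\xi+X_\square\xi-\xi X_\square+O(T^{-4}).
\end{equation}

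\begin{prop}\label{prop:count}
Let $x$ lie in a fixed compact subset of $G(K_v)$, and let $Q\ge2$ and $S\subset U$. Suppose that to each $u\in S$ there is attached a rational flag $F_\bullet$, depending only on $ua\bK_v$. Put $\Phi_i=(xua)^{-1}F_i$. Assume that $\Ht(F_i)\le Q$ and $D(\Phi_i)\le Q$ for all $i$. If $Q<T^s$, assume also that $(\Phi_{3s},\Phi_{3s+1})$ is compatible. Then $S$ is covered by $\ll Q^{Cs}$ cosets of $U_m$.
\end{prop}

The proof descends along a chain of subgroups from $U$ to $U_m$. At each step, two elements of $S$ differ by a corner matrix of small rank, and there are few such matrices.

\begin{proof}
We may assume that $Q$ is large. Write $Q=T^\ell$, and put $j_1=\lfloor n/3\rfloor$, $n_1=\lfloor n/12\rfloor$, $k_1=n_1m$. Let $k_0$ be a large constant, independent of $m$ and $Q$.

\emph{Step 1: graphs.} For $\Phi=\Phi_i$, let $I$ attain the maximum defining $D(\Phi)$. Then $\|I\|\le\ell/2$ and $|p_I|\ge Q^{-1}$. So $\Phi$ is the graph over the coordinates $I$ of a matrix $A$ all of whose minors have modulus at most $Q$. For any $g\ge1$, the set $I$ omits at most $\ell/(2g)$ indices $\le i-g$, and contains at most $\ell/(2g)$ indices $>i+g$.

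Given $u\in S$, list the singular values greater than $1$ of $A$ for $i=3s,3s+1,j_1,n-j_1$. Add to the list the heights of Bombieri--Vaaler bases of $F_{j_1}$ and $F_{n-j_1}^\perp$. The list has at most $6n$ entries, each at least $1$, with product at most $Q^8$. Let $\mathsf N(k)$ be the number of entries exceeding $q^{k/8}$. Then
\begin{equation}\label{=N}
\sum_{k\ge1}\mathsf N(k)\le64\ell m,\qquad \mathsf N(k_1)\le C\ell/n.
\end{equation}
There are $\ll Q$ possible functions $\mathsf N$, so we may assume that $\mathsf N$ is the same for all $u\in S$.

Put $r(k)=\mathsf N(k)+\ell/n$ and $\lambda_k=q^{\min(k,k_1)/8}$. The matrix $A$ has norm at most $\lambda_k$ on a subspace of codimension at most $Cr(k)$. Taking $g=n_1$ we obtain two facts.
\begin{enumerate}
\item[(L1)] On a subspace of $E_b$ of codimension at most $Cr(k)$ there is a linear map $\eta\mapsto f\in\Phi_{j_1}$ with $f-\eta\in E^{>j_1-n_1}$ and $\|f\|\le\lambda_k\|\eta\|$.
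\item[(L2)] For $f$ in a subspace of $\Phi_{j_1}$ of codimension at most $C\ell/n$, the coordinates of $af$ with index $>n/2$ have modulus at most $T^{-n_1}\|af\|$.
\end{enumerate}
For (L2), require that the $I$-part $f_I$ of $f$ be supported on indices $\le j_1+n_1$ and that $\|f\|\le T^{n_1}\|f_I\|$. The ratio in question is then at most $T^{n_1-n+2(j_1+n_1)}\le T^{-n_1}$. Both facts hold also for row vectors $f^*\in\Phi_{n-j_1}^\perp$, with the indices reversed and $f^*a^{-1}$ in place of $af$.

\emph{Step 2: the product formula.} Let $u,uh\in S$. Consider the $K$-rational pairing $\mathsf B$ between $F_{n-j_1}(u)^\perp$ and $F_{j_1}(uh)$. Over $K_v$ it becomes the pairing
$$f^*(1+X)f=(f^*a^{-1})h(af),\qquad f^*\in\Phi_{n-j_1}(u)^\perp,\quad f\in\Phi_{j_1}(uh).$$
We claim that
\begin{equation}\label{=rank}
\|h-1\|\ll q^{-k},\quad k_0\le k\le k_1\quad\Longrightarrow\quad\operatorname{rank}\mathsf B\le Cr(k).
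\end{equation}
In the standard $v$-adic norms $\mathsf B$ is bounded. By (L2) it is the sum of a form of norm $\ll q^{-k}$ and a form of rank $r_0\le C\ell/n$.

Discard the basis vectors of height greater than $q^{k/8}$; there are at most $2\mathsf N(k)$ of them. Take a non-zero minor of size $\rho\ge r_0$ on the remaining vectors. The product formula gives $1\ll q^{k\rho/4}q^{-k(\rho-r_0)}$. Since $k_0$ is large and $\rho,r_0$ are integers, $\rho\le2r_0$. This proves \eqref{=rank}.

Now take lifts $f,f^*$ of $\eta,\eta^*$ as in (L1). The difference $f^*Xf-\eta^*X_\square\eta$ involves only entries $X_{li}$ with $l-i<n-j_1+n_1$. By \eqref{=X} it is $\ll T^{-n/4}\|X\|\|\eta\|\|\eta^*\|$. Moreover $|f^*f|\le\lambda_k^2\|\eta\|\|\eta^*\|$. Consequently, for every $k\ge1$,
\begin{equation}\label{=approx}
X_\square=\big(\text{a matrix of rank}\le\operatorname{rank}\mathsf B+Cr(k)\big)+O(\lambda_k^2+T^{-n/4}\|X\|).
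\end{equation}

\emph{Step 3: descent to $\|X\|\le1$.} Consider the sets
\begin{align*}
U^k&=\{h\in U:\|h_\square\|\le q^{-k}\},&k_0&\le k\le nm,\\
\widetilde U^k&=\{h\in U:\|X_\square\|\le q^k\},&-m&\le k\le nm.
\end{align*}
By the choice of $U$ and by \eqref{=X}, the corner is additive on each of them up to a strictly smaller error. So they are subgroups. In each chain, the rescaled corner modulo $\varpi$ embeds the successive quotients in $\mathrm{Mat}_b(\mathbb F_q)$. We have $U^{nm}\subset\widetilde U^{nm}$ and $\widetilde U^{-m}=U_m$.

Let $u,uh\in S$ with $h\in U^k$. Then $\operatorname{rank}\mathsf B\le Cr(k)$, by \eqref{=rank} at $\min(k,k_1)$ and by \eqref{=N}. Conjugate \eqref{=approx} by $a$. This multiplies the moduli of the corner entries by at most $T^{-2n+4b}$. Since $\|X\|\ll T^{2n}q^{-k}$ and $k\le nm$, the error becomes smaller than $q^{-k}$. Thus the image of $h$ in $\mathrm{Mat}_b(\mathbb F_q)$ has rank at most $Cr(k)$.

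Next let $h\in\widetilde U^k$ with $k\ge k_0$. Then $\|h-1\|\le q^{-k_1}$ by \eqref{=X}. So \eqref{=rank} and \eqref{=approx} show again that the image has rank at most $Cr(k)$.

There are at most $q^{2br}$ matrices of rank at most $r$ in $\mathrm{Mat}_b(\mathbb F_q)$. Hence each coset meeting $S$ contains at most $q^{Cbr(k)}$ cosets of the next subgroup that meet $S$. By \eqref{=N}, $\sum_{k=1}^{nm}r(k)\le C\ell m$. The index of $U^{k_0}$ in $U$ and the steps $0<k<k_0$ cost a constant factor. So $S$ meets $\ll Q^{Cs}$ cosets of $\widetilde U^0$.

\emph{Step 4: descent to $U_m$.} If $\ell\ge s$ we are done, because $[\widetilde U^0:U_m]\le T^{b^2}\le Q^{4s}$. Let $\ell<s$, and let $u,uh\in S$ with $h\in\widetilde U^k$, $k\le0$. Then $c=1+X\in\bK_v$, so $u$ and $uh$ have the same flag and $\Phi_i(uh)=c^{-1}\Phi_i(u)$. Compatibility at both points and \eqref{=conj} give
$$|f^*(X_\square\xi-\xi X_\square)f|\le T^{-1}\|f^*\|\|f\|,\qquad f\in\Phi_{3s}(u),\quad f^*\in\Phi_{3s+1}(u)^\perp.$$

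Since $\|I\|<s/2$, the set $I$ for $\Phi_{3s}$ contains $[1,b]$, and the set $I$ for $\Phi_{3s+1}$ lies in $[1,3b]$. So every $\eta\in E_b$ lifts along the graph to an $f$ with $X_\square f=X_\square\eta$. By the choice of $v$, every functional $\eta^*$ on $E'$ is $\zeta\xi|_{E'}$ for a row vector $\zeta$ of the same norm that vanishes on $E_{3b}+E'$. We may take $\zeta$ linear in $\eta^*$. It lifts along the graph to an $f^*$ that agrees with $\zeta$ on $E^{>3b}$.

For these lifts, the left side above is $|\eta^*X_\square\eta|$. Both lifts have norm at most $q^{(k+m)/8}$ on subspaces of codimension at most $\mathsf N(k+m)$. For $k>-m$ we have $T^{-1}q^{(k+m)/4}<q^k$, so the image of $h$ has rank at most $2\mathsf N(k+m)$. By \eqref{=N} these steps cost a further factor $Q^{Cs}$.
\end{proof}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

Let $\mathfrak S\subset\bar H(\A)$ be a Siegel set that covers $[H]$, with $\mathfrak SU=\mathfrak S$. It has finite volume. Its elements have the form $x=\exp(-\beta)g$, with $g$ in a compact set. Here $\beta$ is a real cocharacter of a fixed maximal $K$-split torus of $H\cap\SL_n$, and $\exp\beta$ is the Archimedean element that acts on the weight spaces with moduli $e^{\beta_i}$. In particular $x_v$ lies in a compact set, and $\sz x\asymp\exp(\|\beta\|_1/2)$.

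The next lemma controls the cusps of $[H]$. It is trivial when $\bar H$ is anisotropic.

\begin{lemma}\label{lem:cusp}
For large $m$, every relevant $x\in\mathfrak S$ satisfies $\sz x\ll R(x)^C$.
\end{lemma}
\begin{proof}
Write $R(x)=T^\ell$. Since $T^{-2}\ll y_i\le T$, every rational line or hyperplane has height $\gg T^{-Cn}$ at $xa$, and hence also at $x$. Taking those spanned by weight vectors gives $\|\beta\|_\infty\le Cn\log T$.

Put $g=\lceil1+2\ell/n\rceil$. We claim that $F_j$ satisfies the hypothesis of Lemma \ref{lem:HM} with $r=Cg$. This is trivial if $g>n/4$. Otherwise $\prod_{l=j}^{j+g}T^2y_l\ge T^{2g+2-4\ell/n}\ge T^3$, so $(\Phi_j,\Phi_{j+g})$ is compatible.

Suppose that the claim fails along a sequence with $m\to\infty$. Pass to a subsequence on which $g$ and the filtration $V_\bullet$ are constant, and $x_v,\Phi_j,\Phi_{j+g},a\Phi_j$ converge. Lemma \ref{lem:xi}(ii) applies to the limit of $\Phi_j$. So the coordinate projection $\Phi_j\to E_{j_+}$ is uniformly bounded below on a subspace of codimension at most $Cg$. Multiplication by $a$ moves this subspace to within $O(T^{-2})$ of $E_{j_+}$.

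Thus the limit $\Lambda$ of $a\Phi_j=x_v^{-1}F_j$ satisfies $\dim(\Lambda\cap E_{j_+})\ge j-Cg$. Dually, $\dim(\Lambda+E_{j_-})\le j+Cg$. By (G2), $\Lambda$ satisfies the required inequalities with respect to the limits of the weight subspaces $x_v^{-1}V_i$. These inequalities are open conditions, which is a contradiction.

By the claim, $F_j$ has a non-zero Pl\"ucker coordinate of large weight in a rational basis of weight vectors. The product formula and \eqref{=HD} give
$$\log R(x)\ge\log\Ht(F_j,x)\ge\|\beta\|_1/10-C(1+\ell/n)\|\beta\|_\infty-O(1).$$
Now $\|\beta\|_\infty\le\eps\|\beta\|_1$ and $(\ell/n)\|\beta\|_\infty\le C\log R(x)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:major}
For every $R_0$ there is a compact $\Omega\subset\bar H(\A^v)$ such that, for large $m$, every relevant $x\in\mathfrak S$ with $R(x)\le R_0$ lies in $\bar H(K)\Omega U_m$.
\end{lemma}
\begin{proof}
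By Lemma \ref{lem:cusp} these $x$ lie in a compact set. By \eqref{=HD}, their flags $F_\bullet$ lie in a finite set independent of $m$, and the $D(\Phi_i)$ are bounded. Thus $x_v^{-1}F_\bullet=a\Phi_\bullet$ is within $O(T^{-2})$ of $E_\bullet$. By compactness, for large $m$ only flags in $H(K_v)E_\bullet$ occur.

By (G1), $E_\bullet$ has trivial stabilizer in $\bar H$. So a rational flag in its orbit is $\gamma^{-1}E_\bullet$ with $\gamma\in\bar H(K)$. Replace $x$ by $\gamma x$ and $F_\bullet$ by $E_\bullet$; this does not change $\Phi_\bullet$. Then $x$ still lies in a compact set, and $x_v\to1$ uniformly as $m\to\infty$.

We may thus write $x_v=h\in U$, and then $\Phi_i=c^{-1}E_i$ with $c=1+X$. We have $D(\Phi_j)=\|c^{-1}p_{E_j}\|$. Up to sign and $O(\|h-1\|^2)$, the corner entries of $h$ are coordinates of $h^{-1}p_{E_j}$. So the boundedness of $D(\Phi_j)$ gives first $\|h-1\|\ll T^{-2(n-b)}$, and then $\|X\|\ll1$.

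The pair $(\Phi_{3s},\Phi_{3s+1})$ is compatible. Take $f=c^{-1}e_i$ with $i\le b$, and $f^*=\zeta c$ with $\zeta$ integral and vanishing on $E_{3b}+E'$. Then $\|f^*\|\le1$ and $\zeta\xi e_i=0$. By \eqref{=conj},
$$|\zeta\xi X_\square e_i|\le T^{-1}\max(1,\|X\|).$$
By the choice of $v$, $\zeta\xi$ runs over all integral functionals on $E'$. Hence $\|X\|\le T^{-1}$, that is, $h\in U_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The volume of $U_m$ is at least a fixed power of $T^{-1}$. By Proposition \ref{prop:sup}(i), the points that are not relevant contribute $o(\vol U_m)$ to $\int_{\mathfrak S}|\varphi_m|$.

For $x\in\mathfrak S$ and $R\ge1$, let $S$ be the set of $u\in U$ such that $xu$ is relevant and $R(xu)\le R$. By \eqref{=HD} and Lemma \ref{lem:cusp}, it satisfies the height conditions of Proposition \ref{prop:count} for some $Q$ with $R\le Q\ll R^C$. If $Q<T^s$ then $T^4y_{3s}y_{3s+1}\ge T^3$, so the compatibility condition holds as well. Thus $S$ has volume $\ll R^{Cs}\vol U_m$.

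For small $\eps$ we have $Cs\le n/20-1$. Average over $U$, apply Proposition \ref{prop:sup}(ii), and sum over dyadic $R$. We find that the relevant points with $R(x)>R_0$ contribute $\ll R_0^{-1}\vol U_m$.

Let $\Omega$ be any compact set containing the one in Lemma \ref{lem:major}. For large $m$, the set $\Omega U_m$ injects into $[H]$. Since $\varphi_m$ is $U_m$-invariant and $\sigma$ is continuous,
$$\frac{\cP_\sigma(\varphi_m)}{\vol U_m}=\int_\Omega\varphi_m(h)\sigma(h)dh+O(R_0^{-1})+o(1),$$
where the $O$-constant does not depend on $\Omega$.

For $h\in H(\A^v)$, formula \eqref{=phim} is an average of $\nu\mapsto\varphi(\nu h)\psi(\nu)^{-1}$ against a probability measure on $N(K)\backslash N(\A)$. The groups $N_m$ exhaust $N(K_v)$, so any limit of these measures is $N(K_v)$-invariant. Since $N(K_v)$ is a direct factor of $N(\A)$ and $N(K)N(K_v)$ is dense, the limit is the Haar measure. So $\varphi_m(h)\to W^v(h)$ boundedly. Now let $\Omega$ and $R_0$ grow, and use Proposition \ref{prop:conv}.
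\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollaries \ref{cor:tor}, \ref{cor:simple} and \ref{cor:radon}}\label{sec:main}

After conjugating $H$ we may assume that $1\in\mathcal X$. It remains to show that the Whittaker integrals cannot all vanish. This is a local matter.

\begin{lemma}\label{lem:local}
Let $w$ be any place, and let $\sigma$ be a bounded continuous function on $H(K_w)$ with central character $\omega_w^{-1}$. Suppose that $\int_{\bar H(K_w)}W(\gamma h)\sigma(h)dh=0$ for all Whittaker functions $W$ of $\pi_w$ and all $\gamma\in\mathcal X(K_w)$. Then $\sigma(1)=0$.
\end{lemma}
\begin{proof}
For $f\in C_c^\infty(\SL_n(K_w))$ put $M(g)=\int f(\gamma)W(\gamma g)d\gamma$. Harish-Chandra's function satisfies $\Xi(g)\ll\sz g^{-n/4}$, because $\frac12\sum_{i<l}|\beta_i-\beta_l|\ge\frac n4\|\beta\|_1$ when $\sum\beta_i=0$. By Lemma \ref{lem:gauge} and H\"older's inequality,
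$$\int|f(\gamma)W(\gamma g)|d\gamma\ll\Xi(g)^{2/5}\ll\sz g^{-n/10}.$$
By \eqref{=vol} and Fubini's theorem, $\int_{\bar H}M\sigma=0$.

Let $g_t=\diag(t1_s,1_{n-2s},t^{-1}1_s)$ with $|t|\to\infty$, and write $h^t=g_t^{-1}hg_t$. The class of functions $M$ is stable under conjugation by $g_t$. So
\begin{equation}\label{=M}
\int_{\bar H(K_w)}M(h^t)\sigma(h)dh=0.
\end{equation}

Consider the set of $h$ with $\sz{h^t}\le R$. Since $p_{E_j}$ has top weight for $g_t$, we have $\Ht(E_j,h)\le\sz{h^t}$. So $\sz h\ll R^5$ by \eqref{=stab}. By \eqref{=vol}, the set is covered by $\ll R^{Cs}$ translates of a small fixed neighborhood of $1$.

If $h$ and $hu$ lie in the set, with $u$ near $1$, then $\sz{u^t}\le R^2$. So the minors of the $s$-corner of $u^t$ are $\ll R^2$. By the singular value decomposition, the $s\times s$ matrices with this property are covered by $\ll R^{Cs}$ unit balls. The corner of $u^t$ is $t^2$ times that of $u$. By (G1) we conclude that
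$$\vol\{h:\sz{h^t}\le R\}\ll R^{Cs}|t|^{-2\dim\bar H}.$$
Thus, after multiplying \eqref{=M} by $|t|^{2\dim\bar H}$, the range of large $\sz{h^t}$ is negligible uniformly in $t$.

If $\sz{h^t}$ is bounded, then $h$ lies in a compact set and its corner tends to $0$. By (G1), $h=\exp(t^{-2}Y)$ with $Y\in\fh\cap\mathfrak{sl}_n$ bounded. For fixed $Y$, the element $h^t-1$ tends to the $s$-corner of $Y$. Let $\mathfrak c$ be the space of these corners. In the limit, \eqref{=M} becomes
$$\sigma(1)\int_{\mathfrak c}M(1+Y)dY=0.$$

It remains to find $M$ for which this integral is non-zero. Let $\gamma_0\in\SL_n$ be a signed permutation that fixes $e_1,\dots,e_j$ and moves the corner up by one row. For $\gamma$ near $\gamma_0$, the space $\gamma^{-1}E_j$ is the graph of a small matrix over $E_j$. So $\Ht(E_j,\gamma(1+Y))$ dominates all minors of $Y$. By Lemma \ref{lem:gauge} and the covering bound above, $\int_{\mathfrak c}W(\gamma(1+Y))dY$ is continuous at $\gamma_0$.

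The group $\gamma_0(1+\mathfrak c)\gamma_0^{-1}$ is lower triangular and lies in $\GL_{n-1}$. By (W3) we can choose $W$ so that the integrand at $\gamma_0$ is a non-zero, non-negative function. Take $f\ge0$ concentrated near $\gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:small} we may assume that $H$ is $\eps$-small. Suppose that $\cP_\sigma=0$ on $\pi$. Apply Theorem \ref{thm:limit} to $\gamma H\gamma^{-1}$ for $\gamma\in\mathcal X(K)$. After translating $W^v$ we obtain
$$\int_{\bar H(\A^v)}W^v(\gamma h)\sigma(h)dh=0$$
for all factorizable $W^v$. By Proposition \ref{prop:conv} and Theorem \ref{thm:CLX}, this holds for all $\gamma\in\mathcal X(\A^v)$.

Let $\Sigma\not\ni v$ be a large finite set of places, and let $W^\circ$ be the normalized spherical Whittaker function outside $\Sigma\cup\{v\}$. For $h\in H(K_\Sigma)$ put
$$\sigma_\Sigma(h)=\int_{\bar H(\A^{\Sigma\cup\{v\}})}W^\circ(h')\sigma(hh')dh'.$$
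This function is bounded and continuous. Take $\gamma$ to be trivial outside $\Sigma$, and apply Lemma \ref{lem:local} at each place of $\Sigma$ in turn. We get $\sigma_\Sigma(1)=0$.

By Proposition \ref{prop:conv}, $\sigma_\Sigma(1)\to\sigma(1)$ as $\Sigma$ grows. Hence $\sigma(1)=0$. Every right translate of $\sigma$ also annihilates $\pi$, so $\sigma=0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:tor}, \ref{cor:simple} and \ref{cor:radon}]
In Corollary \ref{cor:tor}, the torus $H=\mathrm{Res}_{L/K}\mathbb G_m$ has dimension $n$ and $\bar H$ is anisotropic.

In Corollary \ref{cor:simple} we have $\dim H\le Cn$, by the description of the small modules in the proof of Lemma \ref{lem:small}. Cusp forms with unitary central character are bounded, so Theorem \ref{thm:main} applies.

For Corollary \ref{cor:radon}, let $\varphi\neq0$ be a cusp form whose integrals over all $[H]g$ vanish. Then $\cP_1$ vanishes on the closed span of its translates among the smooth cusp forms. This span contains an irreducible cuspidal representation, contrary to Theorem \ref{thm:main}.
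\end{proof}

\end{document}
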